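\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\C{\mathbb C}\newcommand\Z{\mathbb Z}\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}\newcommand\cE{\mathcal E}\newcommand\cQ{\mathcal Q}
\newcommand\cI{\mathcal I}\newcommand\cB{\mathcal B}\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}\newcommand\dbar{\overline\partial}
\newcommand\wt{\widetilde}\newcommand\eps{\varepsilon}
\DeclareMathOperator\rk{rk}\DeclareMathOperator\rank{rank}
\DeclareMathOperator\ch{ch}\DeclareMathOperator\Cone{Cone}
\DeclareMathOperator\End{End}\DeclareMathOperator\tr{tr}
\newcommand\vir{\mathrm{vir}}\newcommand\vd{\mathrm{vd}}
\renewcommand\Re{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\title[Spin(7) instantons and counting sheaves]{Compact moduli spaces of Spin(7) instantons and counting sheaves on Calabi-Yau 4-folds}
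\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a derived autoequivalence carries any Gieseker moduli space $M$ on a projective 4-fold with holonomy $SU(4)$ onto an \emph{entire} moduli space of slope semistable sheaves, all of them locally free. The main step is a sharp Bogomolov inequality in large rank, together with its equality case.

So when there are no strictly semistable sheaves, $M$ is the moduli space of all Spin(7) instantons with some Chern character. These instantons cannot bubble, even after a small deformation of the Spin(7) structure, and their virtual cycle is that of Borisov-Joyce and Oh-Thomas. Thus the DT$^4$ invariants of $M$ are instanton counts of the kind first proposed by Donaldson-Thomas.
\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be a smooth projective 4-fold with holonomy $SU(4)$. Fix a very ample $\cO(1)$, a Ricci-flat K\"ahler form $\omega$ in $H=c_1(\cO(1))$, and a normalised holomorphic volume form $\Omega$. There are two approaches to counting bundles on $X$.

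\subsection*{Instantons \cite{DT,CL}}
The form $\Phi_0=\frac12\omega^2+\Re\Omega$ is a Spin(7) structure. Any Spin(7) structure $\Phi$, closed or not, splits $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{21}$. A unitary connection is an \emph{instanton} if its trace-free curvature $F_A$ satisfies
$$\pi_7F_A\ =\ 0.$$
Let $\cI_\Phi(w)$ be the moduli space of instantons with fixed determinant, on all hermitian bundles of Chern character $w$. The equation is elliptic modulo gauge. So if $\cI_\Phi(w)$ is compact, oriented and free of reducibles, it has a virtual cycle: the Euler class of a Fredholm section. Donaldson-Thomas proposed defining invariants in this way.

The obstacle is compactness, since instantons can bubble and become singular \cite{Ti}. When $w$ is a Hodge class the $\Phi_0$-instantons are the Hermitian Yang-Mills connections \cite{Le}. This allowed Cao-Leung to carry out the proposal under the hypothesis that
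\begin{equation}\tag{$*$}
\text{\emph{every Gieseker semistable sheaf of class $w$ is a slope stable bundle.}}
\end{equation}
The moduli spaces of most interest, such as Hilbert schemes, contain no bundles at all.

\subsection*{Sheaves \cite{BJ,OT1,OT2}}
The second approach gives up connections. Let $M$ be a nonempty moduli space of Gieseker stable sheaves of Chern character $v$, and suppose there are no strictly semistable sheaves in this class. Then $M$ is projective. Given an orientation (see \cite{JU}), Borisov-Joyce construct
$$[M]^{\vir}_{BJ}\ \in\ H_{\vd}(M,\Z),\qquad \vd=2-\chi(v,v),$$
by gluing finite dimensional models of the instanton equation. Oh-Thomas construct an algebraic cycle $[M]^{\vir}$ and prove that the two agree over $\Z[\frac12]$. Integrals over these cycles are the DT$^4$ invariants.

\subsection*{Syzygy bundles}
We prove that $(*)$ can always be arranged, so the first approach is as general as the second. The syzygy sheaf of $F(t)$,
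$$K_t(F)\ =\ \ker\big(H^0(F(t))\otimes\cO\to F(t)\big),\qquad t\gg0,$$
is the image of $F$ under an autoequivalence of $D^b(X)$ \cite{ST}. Let $\Psi$ be a composition of four of these, with rapidly increasing $t$.

\begin{Thm}\label{A}
Fix the Hilbert polynomial $P$ of a Gieseker semistable sheaf of any dimension. Then $\Psi$ can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] If $F$ is Gieseker semistable with polynomial $P$, then $\Psi(F)$ is a slope semistable vector bundle. It is slope stable if and only if $F$ is Gieseker stable.
\item[(ii)] Any slope semistable reflexive sheaf with the same rank and degree as these bundles, and with $\ch_2\cdot H^2$ at least as large, is one of them.
\end{enumerate}
\end{Thm}

The substance is (ii). It says that the new moduli space has no further components. It also leaves no candidate for a singular limit of instantons, even though such limits do not remember $\ch_3$ or $\ch_4$. With $M$ as above, put $w=\Psi(v)$.

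\begin{Thm}\label{B}
The moduli space $\cI_{\Phi_0}(w)$ is homeomorphic to $M$. For every Spin(7) structure $\Phi$ sufficiently $C^\infty$-close to $\Phi_0$, the moduli space $\cI_\Phi(w)$ is compact, has no reducibles, and lies in a prescribed neighbourhood of $M$.
\end{Thm}

Retracting that neighbourhood, we may view its virtual cycle as a class on $M$.

\begin{Thm}\label{C}
Orientations of $M$ orient these $\cI_\Phi(w)$, and
$$[\cI_\Phi(w)]^{\vir}\ =\ [M]^{\vir}_{BJ}\quad\text{in }H_{\vd}(M,\Z).$$
By \cite[Theorem 4]{OT2} this is also the algebraic cycle $[M]^{\vir}$ after inverting $2$.
\end{Thm}

For instance each Hilbert scheme of points, curves or surfaces in $X$ is a union of such instanton moduli spaces. When $\vd=0$ the DT$^4$ invariant is the signed number of \emph{all} solutions of a small transverse perturbation of the instanton equation. We make no claim about large deformations of $\Phi_0$, nor that varying $\Phi$ alone achieves transversality.

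\subsection*{A sharp Bogomolov inequality}
If $F(t)$ has slope $n$ then $K_t(F)$ has degree $-c$ of order $n$, and rank about $cn^3/24$. Theorem \ref{A} holds because these sheaves are extremal.

\begin{Thm}\label{D}
Given $C_0$ there is a $C$ such that, for all large integers $n$, every slope semistable sheaf $K$ of degree $-c$ with $0<c\le C_0n$ and $\rank K\ge c\,(n^3/24-C_0n)$ satisfies
$$-\ch_2(K)\cdot H^2\ \ge\ cn/2-C.$$
\end{Thm}

In this range the usual Bogomolov inequality gives only $-\ch_2\cdot H^2\ge0$.

Here is the idea of the proof. Since $\pi_1(X)=1$, the sheaf $K$ is nearly trivial on a surface section. But $K$ has no sections, so $\bigoplus_jH^1(K(-j))$ must be large. We bound this module by restricting to the cokernel of a general \emph{matrix} of linear forms. Unlike for a hyperplane, the cohomology of this restriction comes from extensions of $K$ by bundles of controlled slope on $X$. These we can test against stability. When the bound is attained they produce the sequence $0\to K\to\cO^N\to F(t)\to0$.

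\subsection*{Earlier work}
Joyce-Song \cite{JS} used the same twists to embed $M$ as an open set in a space of simple bundles, and Cao-Leung used this to study orientations. That embedding gives no control on stability or on other components. Slope stability of syzygy sheaves was proved for line bundles on surfaces in \cite{ELM}, for rank one sheaves in \cite{Re}, and for Gieseker stable sheaves on surfaces in \cite{Sy}. The comparison in Theorem \ref{C}, for moduli spaces satisfying $(*)$, is indicated in the appendix of \cite{CL}; see also \cite[Section 3.9]{BJ}. We deduce it from the global chart of \cite{OT2}.

The closest analogue of Theorem \ref{A}(ii) known to us is the description of a whole moduli space of torsion sheaves on 3-folds by Feyzbakhsh-Thomas \cite{FT}, which assumes the conjecture of \cite{BMT}. Our Section \ref{bog} is modelled on tilt stability \cite{BMT} and on Feyzbakhsh's bounds for sections \cite{Fe}, but uses no results from that theory. Lemma \ref{gap} is a statement of the kind conjectured in \cite{FLZ}.

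\subsection*{Notation}
Recall that $X$ is simply connected and $H^p(\cO(j))=0$ for $0<p<4$ and all $j$. We write
$$\rk=H^4\cdot\rank,\quad \deg=c_1\cdot H^3,\quad \mu=\deg/\rk,\quad \ch_2^\beta=\ch_2-\beta\deg+\tfrac12\beta^2\rk,$$
where from now on $\ch_2$ means $\ch_2\cdot H^2\in\frac12\Z$. On linear sections of $X$ we lower the powers of $H$ accordingly. \emph{Semistable} means torsion-free and slope semistable; Gieseker stability is always named. The \emph{slopes} of a sheaf are those of the Harder-Narasimhan (HN) factors of its torsion-free quotient. Polynomials are ordered by their values at large arguments. Constants $C$ may change from line to line, but never depend on the rank of a sheaf.

\section{Energy}
Let $S\subset Y\subset X$ be general linear sections of dimensions 2 and 3. We always take $S$ from one fixed closed ball in the space of smooth surface sections; this ball is Zariski dense. Then $S$ is simply connected, $K_S=\cO_S(2)$, and $H^1(\cO_S(j))=0$ for all $j$. For a constant $\kappa_0$,
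\begin{equation}\label{RR}
\chi(E_S(-j))\ =\ \ch_2^{j+1}(E)+\kappa_0\rk E.
\end{equation}
We use three standard theorems.
\begin{itemize}
\item \emph{Bogomolov.} If $E$ is semistable then $\Delta(E):=\frac12\rk E\,\mu(E)^2-\ch_2E\ge0$.
\item \emph{Grauert-M\"ulich} \cite[proof of Theorem 3.1.2]{HL}. Restrict a torsion-free $E$ to a general linear section. If two consecutive slopes differ by more than 1, that step of the HN filtration is the restriction of a saturated subsheaf of $E$.
\item \emph{Langer} \cite[Theorem 3.1]{La}. If $E$ is semistable, the HN factors $E_a$ of its restriction to a general hyperplane satisfy $\sum\rk E_a\,(\mu(E_a)-\mu(E))^2\le2\Delta(E)$.
\end{itemize}
Define the \emph{energy} of a torsion-free sheaf with HN factors $E_a$ by
$$\cE(E)\ :=\ \sum\rk E_a\,\mu(E_a)^2-\ch_2E\ =\ \sum\big(\tfrac12\rk E_a\,\mu(E_a)^2+\Delta(E_a)\big).$$
The HN polygon of an extension lies below that of the direct sum. So Langer's inequality bounds $\sum\rk\cdot\,\mu^2$ for a general hyperplane restriction by $2\cE(E)$. In particular $\cE(E_S)\le9\,\cE(E)$.

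The only analytic input to Theorem \ref{A} is the following, proved in Appendix \ref{app}.

\begin{lem}\label{gap}
Every stable bundle $E\not\cong\cO_S$ on $S$ has $\rank E\le C\cE(E)$.
\end{lem}

\begin{prop}\label{triv}
For torsion-free $E$ on $X$, general $S$ and all $j\in\Z$,
$$h^1(E_S(j))\le C\cE(E)\quad\text{and}\quad \chi(E_S)-h^2(E_S)\ge\rank E-C\cE(E).$$
\end{prop}

\begin{proof}
Refine the HN filtration of $E_S$ to have stable factors $B$. Their energies sum to $\cE(E_S)$, so it suffices to prove both bounds for $B$. If $B^{**}=\cO_S$ then $\cE(B)$ is the colength of $B$ and they are clear. Otherwise $\rank B\le C\cE(B)$ by Lemma \ref{gap}, so the second bound follows from the first.

Let $D\subset S$ be a general hyperplane section. A semistable bundle on $D$ has $h^0=0$ if its degree is negative, and $h^0\le\deg+\rank$ otherwise. Hence
$$\sum\nolimits_{j\le1}h^0(B_D(j))\ \le\ C(\rank B+\cE(B))\ \le\ C\cE(B).$$
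This bounds $h^0(B(1))$, and likewise $h^2(B(1))=h^0(B^*(1))$. So it bounds $h^1(B(1))$ by \eqref{RR}. The inequality $h^1(B(j-1))\le h^1(B(j))+h^0(B_D(j))$ then deals with all $j\le1$. For $j>1$ apply Serre duality to $B^{**}$, noting that $B^{**}/B$ has length at most $\cE(B)$.
\end{proof}

\section{Matrix hyperplane sections}
Let $L$ be a $k\times k$ matrix of linear forms. For $E\in D^b(X)$ set
$$E_L:=\Cone\big(E(-1)^k\xrightarrow{L}E^k\big),\qquad E_\Sigma:=(E_Y)_L,\qquad E_Z:=(E_S)_L.$$
These live on a 3-fold, a surface and a curve. Each is a hyperplane section of the previous one.

In each argument we first fix finitely many sheaves, then choose $S\subset Y$ general, then $k$ sufficiently divisible and $L$ very general. So restrictions of sheaves are sheaves, and exact sequences stay exact. Write $\bar h^p=h^p/k$. Specialising $L$ to a scalar matrix gives
\begin{equation}\label{semi}
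\bar h^p(E_L)\le h^p(E_Y),\qquad \bar h^p(E_\Sigma)\le h^p(E_S),\qquad \chi(E_\Sigma)=k\chi(E_S).
\end{equation}

The advantage of matrices is the theorem on noncommutative rank \cite{FR,IQS}. Let $U=H^0(\cO(1))$, and call a linear map $W_1\otimes U\to W_0$ a Kronecker module, with \emph{defect} $\dim W_1-\dim W_0$. The theorem says that if no submodule has positive defect, then $L\colon W_1^k\to W_0^k$ is injective for suitable $k$ and general $L$. Dually, $L$ is surjective if no quotient has negative defect.

\begin{lem}\label{gen}
For any $E\in D^b(X)$ there is a vector bundle $\Gamma$ on $X$ and a map $\Gamma\to E$, both independent of $L$, such that
\begin{enumerate}
\item[(i)] $H^0(\Gamma_L)\to H^0(E_L)$ is onto,
\item[(ii)] $\Gamma_\Sigma(j)$ and $\Gamma_Z(j)$ have no higher cohomology for $j\ge5$,
\item[(iii)] the slopes of $\Gamma$, and of $\Gamma_S$ for any smooth $S$, are at least $-4$.
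\end{enumerate}
\end{lem}

\begin{proof}
In the Kronecker module $H^1(E(-1))\otimes U\to H^1(E)$, let $W$ be minimal among the submodules of maximal defect. Every nonzero quotient of $W$ has positive defect, while the quotient by $W$ has no submodule of positive defect. So $L$ is surjective on $W$, and its kernel on $H^1(E(-1))^k$ lies in $W_1^k$.

Let $W'=\ker(W_1\otimes U\to W_0)$. On the projective space $\PP\supset X$ the map $W'\otimes\cO\to W_1\otimes\cO(1)$ is onto, because a cokernel at some point would give a quotient of $W$ with dimensions $(1,1)$. Let $\cN$ be its kernel. The evaluation map $W_1\otimes\cO(1)\to E[1]$ kills $W'\otimes\cO$, so it induces $\cN\to E$.

We have $H^0(\cN)=0$, $H^1(\cN(-1))=W_1$ and $H^1(\cN)=W_0$. Thus $H^0(\cN_L)$ maps onto the kernel of $L$ in $H^1(E(-1))^k$. This proves (i) for
$$\Gamma\ :=\ \cN|_X\oplus\big(H^0(E)\otimes\cO_X\big).$$
Also $H^p(\cN(j))=0$ for $p\ge2$ and $j\ge-\dim\PP$. Since $L$ is onto on $W$, it follows that $\cN_L$ is 1-regular. Tensoring with a linear resolution of the 5-regular sheaf $\cO_X$ shows that $\Gamma_L$ is 6-regular. Hence so are $\Gamma_\Sigma$ and $\Gamma_Z$, giving (ii).

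Finally a torsion-free quotient $B$ of $\Gamma_S$ has $H^1(B_L(5))=0$. So $0\le\chi(B(5))-\chi(B(4))=\deg B+\frac72\rk B$, giving (iii).
\end{proof}

\begin{cor}\label{van}
Let $E$ be torsion-free on $S$. If its slopes are $\le-8$ then $H^0(E_L)=0$. If they are $\ge8$ then $H^1(E_L)=0$.
\end{cor}

\begin{proof}
If the slopes are below $-4$ then $\Gamma_S\to E$ is zero, so $H^0(E_L)=0$. The second claim follows because $H^1(E_L)$ is Serre dual to $H^0(E^*(3)_{L^t})$.
\end{proof}

For a reflexive sheaf $Q$ on $X$ define
$$z(j)\ :=\ \tfrac1k\rank\big(H^1(Q_L(-j))\to H^1(Q_\Sigma(-j))\big).$$

\begin{lem}\label{count}
We have $z(j)\le h^1(Q_S(-j))\le C\cE(Q)$, and
$$\rank Q-h^0(Q)\ \le\ \sum\nolimits_{j\ge1}(j+1)z(j)+C\cE(Q).$$
\end{lem}

\begin{proof}
By \eqref{semi} and Proposition \ref{triv} we get the first claim, and also $\bar h^0(Q_\Sigma)\ge\rank Q-C\cE(Q)$. Put $y(j)=\bar h^1(Q_L(-j))$. The restriction sequences give
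\begin{gather*}
\bar h^0(Q_\Sigma)\le h^0(Q)+h^1(Q(-1))+y(1),\\
h^1(Q(-j))\le h^1(Q(-j-1))+y(j),\qquad y(j)\le y(j+1)+z(j).
\end{gather*}
Since $Q$ and $Q_Y$ are reflexive, $h^1(Q(-j))$ and $y(j)$ vanish for $j\gg0$. Now sum.
\end{proof}

\section{Cuts}
Next we bound $z(i)$ by the Chern character of an object on $X$. Let $n$ be large, and let $Q$ be reflexive with slopes $\le0$ and $\cE(Q)=O(n^2)$.

\begin{prop}\label{cut}
Fix $\eps>0$. For $n\gg0$ and any integer $i\ge3\eps n$ there is an integer $b\in[i-2\eps n,\,i-\eps n]$ and a map $Q\to G$ to a torsion-free sheaf with slopes $\le b$, with the following properties. Write $A$ for its cone and $h(j)=\bar h^0(A_\Sigma(-j))$.
\begin{enumerate}
\item[(i)] The slopes of the cokernel are at least $i-4$.
\item[(ii)] $z(j)\le h(j)\le h(b)$ for all $j\ge i$.
\item[(iii)] $h(b)=\ch_2^{b+1}(A)+O_\eps(1)$.
\end{enumerate}
\end{prop}

We call this a \emph{cut} of $Q$ at $i$.

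\begin{proof}
By Grauert-M\"ulich the positive slopes of $Q_S$ descend to $[0,1]$ in steps of at most 1. So the largest is $O(1+\cE(Q)^{1/3})=o(n)$. Corollary \ref{van} gives
\begin{equation}\label{noH0}
H^0(Q_Z(-j))=0\quad\text{and hence}\quad H^0(Q_\Sigma(-j))=0\qquad\text{for }j\ge\eps n/2.
\end{equation}
Applying Lemma \ref{gen} to $Q(-i)[1]$ gives an extension
$$0\to Q\to\wt Q\to\Gamma(i)\to0.$$
We first find a gap in the slopes of $\wt Q_S$. For $\eps n/2\le j\le i-6$ put
$$g(j)\ :=\ \bar h^0(\Gamma_Z(i-j))-\bar h^0(\wt Q_Z(-j)).$$
By \eqref{noH0}, $kg(j)$ is the rank of $H^0(\Gamma_Z(i-j))\to H^1(Q_Z(-j))$. Let $U_j$ be the image of the corresponding map on $\Sigma$. By Lemma \ref{gen}(ii) it restricts onto the image on $Z$. By \eqref{noH0} the kernel of this restriction contains a copy of $U_{j+1}$. Thus $kg(j)\le\dim U_j-\dim U_{j+1}$, and $\sum g(j)=O(n^2)$ by Proposition \ref{triv}.

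Push $\wt Q_Z$ forward to $\PP^1$ by two general linear forms. It splits as $\bigoplus\cO(a)$; let $kd(j)$ be the number of $a\ge j$. Then
$$g(j)-g(j+1)\ =\ \rk\Gamma-d(j).$$
So $g$ is concave and nonnegative, with sum $O(n^2)$. Its differences are therefore $O_\eps(1)$ at distance at least $\eps n/4$ from the ends of its domain.

Let $m(u)$ be $\rk$ of the part of $\wt Q_S$ with slopes $>u$. Corollary \ref{van} gives $m(j+9)\le d(j)\le m(j-8)$. Hence
$$m(u)\ =\ \rk\Gamma+O_\eps(1)\quad\text{for }u\in[i-2\eps n,\,i-\eps n].$$
So this interval contains boundedly many slopes, and we can pick $b$ in it with no slopes in $(b,b+9]$. By Grauert-M\"ulich the part of $\wt Q_S$ with slopes $>b$ is the restriction of a saturated $R\subset\wt Q$.

Set $G=\wt Q/R$, so that $A=\Cone(R\to\Gamma(i))$ and $\rk A=O_\eps(1)$. The cokernel is a quotient of $\Gamma(i)$, which gives (i).

By Corollary \ref{van}, $H^1(R_Z(-j))=0$ for $j\le b$. So $H^2(R_\Sigma(-b))=0$, and $A_\Sigma(-b)$ has no cohomology in positive degrees. It has none in degree $-1$ by \eqref{noH0}. Now (iii) follows from \eqref{RR}.

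By \eqref{noH0}, $h$ is nonincreasing for $j\ge b$. The map $H^1(Q_L(-j))\to H^1(G_L(-j))$ vanishes for $j=i$ by Lemma \ref{gen}(i). For $j\ge i$ we have $H^0(G_\Sigma(-j))=0$ by Corollary \ref{van}, so $H^1(G_L(-j))$ injects into $H^1(G_L(-i))$. Thus the map vanishes for all $j\ge i$, which gives (ii).
\end{proof}

\section{A sharp Bogomolov inequality}\label{bog}
Fix $C_0$, and let $n$ be a large rational number with denominator at most $C_0$. Write
$$c=-\deg\qquad\text{and}\qquad\theta=-\ch_2-\,nc/2.$$
Let $\cQ$ be the class of torsion-free sheaves with $c\le c_{\max}$ whose HN factors all satisfy $c\ge0$ and $\rank\ge\lambda c$. We need two cases,
$$\text{(I)}\ \ c_{\max}=C_0n,\ \ \lambda=\tfrac{n^3}{24}-C_0n,\qquad
\text{(II)}\ \ c_{\max}=C_0,\ \ \lambda=\tfrac{n^3}{48}-C_0n.$$
They describe the syzygies of sheaves of dimension 4 and 3 respectively. The next result contains Theorem \ref{D}.

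\begin{thm}\label{sharp}
There is a constant $C$ such that, for $n\gg0$, every $Q\in\cQ$ has $\theta(Q)\ge-C$. If also $Q$ is reflexive and $\theta(Q)\le C_0$, there is an exact sequence
$$0\to Q\to G\to T\to0$$
with $G$ reflexive and semistable of degree $0$, and $\cE(G)\le C$. If $T\ne0$ then in case \emph{(I)} it is semistable of slope $n$. In case \emph{(II)} it is pure of dimension $3$ and its subsheaves satisfy $\ch_2\le\frac n2\deg+C$.
\end{thm}

Call $Q$ \emph{$\eta$-minimal} if $\theta(Q')\ge\theta(Q)-\eta$ for all $Q'\in\cQ$ with $c(Q')\le c(Q)$. It suffices to prove both assertions for reflexive $\eta$-minimal $Q$ with $\theta(Q)\le C_0$, allowing $C$ to depend on $\eta$. Indeed for fixed $n$ the function $\theta$ is discrete and, by Bogomolov, bounded below on $\cQ$. So it has a reflexive minimiser, and the case $\eta=0$ gives $\theta\ge-C$ on all of $\cQ$. Then every $Q$ with $\theta(Q)\le C_0$ is $(C+C_0)$-minimal.

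So fix such a $Q$, and let $c=c(Q)$. We have $\cE(Q)=O(n^2)$. Since $h^0(Q)$ is at most the rank of the slope 0 part of $Q$, Lemma \ref{count} gives
\begin{equation}\label{lower}
\lambda c\ \le\ \sum\nolimits_{j\ge1}(j+1)z(j)+O(n^2).
\end{equation}
If $Q\subset G$ with $G$ torsion-free, reflexivity implies that $G/Q$ has no subsheaf of codimension $\ge2$. In particular we need not make $G$ reflexive, since we can pass to $G^{**}$ at the end.

\subsection{The Chern character of a cut}
Let $\beta>0$. Consider any map $Q\to G$ to a torsion-free sheaf with slopes $\le\beta$, whose cokernel $T$ has positive slopes. Let $A$ be its cone and $I$ its kernel. Let $G^+\subset G$ be the part with positive slopes, and put
$$G^-=G/G^+,\qquad p=\deg G^+,\qquad c^-=c(G^-).$$
The last HN factor of $G^-$ receives no nonzero map from $T$, so it receives one from $Q$. Also $Q\to G^-$ has kernel of degree $\le0$ and cokernel of degree $\ge0$. Thus $c^-\le c$ and $G^-\in\cQ$. So minimality and Bogomolov give
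$$s_1:=\eta+\theta(G^-)-\theta(Q)\ge0,\qquad s_2:=\beta p/2-\ch_2G^+\ge0.$$
Directly from these definitions,
\begin{gather}
\ch_2A-\tfrac\beta2\deg A\ =\ \eta+\tfrac{n-\beta}2(c-c^-)-s_1-s_2,\label{eqA}\\
\cE(G)+|\theta(Q)|\ \le\ C(s_1+s_2+\beta p+nc^-+1).\label{eqC}
\end{gather}
Since $\deg A=c+p-c^-$, for $\beta\le n$ we deduce
\begin{equation}\label{eqB}
\ch_2A-\tfrac n2\deg A\ \le\ \eta-\tfrac{n-\beta}2\,p.
\end{equation}

From now on fix a small $\delta>0$, then a much smaller $\eps>0$, and take $n$ large. For a cut we always put $\beta=b+1$.

\begin{lem}\label{top}
$z(j)=0$ for $j\ge(1+\delta)n$.
\end{lem}

\begin{proof}
Cut at $i=\lceil(1+\delta)n\rceil$, so that $\beta\ge n$. By \eqref{eqA},
$$0\ \le\ h(b)\ \le\ -\tfrac\beta2(\deg A-\beta\rk A)+O(1).$$
The slopes of $T$ exceed $\beta+1$ and those of $I$ are $\le0$. So the bracket is at least 1 unless $I=0$ and $T$ has codimension $\ge2$. For large $n$ the latter must hold. Then $T=0$, so $A=0$.
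\end{proof}

\begin{cor}\label{flat}
If $G$ is reflexive and semistable of degree $0$, then $\rank G-h^0(G)$ is bounded in terms of $\cE(G)$. If $\cE(G)=0$ then $G$ is trivial.
\end{cor}

\begin{proof}
Such a $G$ is $\cE(G)$-minimal. So Lemma \ref{top} applies for one fixed $n$, depending only on a bound for $\cE(G)$. Lemma \ref{count} then gives $\rank G-h^0(G)\le Cn^2\cE(G)$. Finally $H^0(G)\otimes\cO\to G$ is injective by semistability, and is an isomorphism when the ranks agree.
\end{proof}

Now cut at $i\in[\delta n,(1-\delta)n]$. Let $T_0$ be the torsion in $T$. Let $T_l$, $l\ge1$, be the HN factors of $T/T_0$, with invariants $r_l=\rk T_l$, $\mu_l$ and $\Delta_l$. Replacing $G$ by the preimage of $T_0$ and the $T_l$ with $\mu_l>n$ gives another cone $A_{>n}$. Put
\begin{align*}
s&:=s_1+s_2+\tfrac{n-\beta}2c^-,\qquad s':=\eta+\tfrac n2\deg A_{>n}-\ch_2A_{>n},\\
u&:=\deg A_{>n}-n\rk A_{>n}=\deg T_0+\sum\nolimits_{\mu_l>n}r_l(\mu_l-n)+n\rk I-\deg I.
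\end{align*}
These are nonnegative, using \eqref{eqB} for $s'$. We have the identity
$$\ch_2^\beta=\big(1-\tfrac\beta n\big)\big(\ch_2-\tfrac\beta2\deg\big)+\tfrac\beta n\big(\ch_2-\tfrac{n+\beta}2\deg+\tfrac{n\beta}2\rk\big).$$
Evaluate the first term on $A$ by \eqref{eqA}. Evaluate the second on $A_{>n}$ and on the remaining $T_l$ separately. The result is
\begin{gather}
\ch_2^\beta(A)\ =\ \frac{c(n-\beta)^2}{2n}+\eta-\sigma,\qquad\text{where}\label{deficit}\\
\sigma=\big(1-\tfrac\beta n\big)s+\tfrac\beta n\Big(s'+\tfrac\beta2u+\sum_{\mu_l\le n}\big(\tfrac12r_l(\mu_l-\beta)(n-\mu_l)+\Delta_l\big)\Big).\notag
\end{gather}
Every term of $\sigma$ is nonnegative, so this one number controls the cut.

\begin{lem}\label{str}
There are $\kappa,C_\delta>0$, independent of $\eps$, with the following property. If $\sigma\le\kappa n^2$ then $I=0$. Let $T'\subset T$ consist of $T_0$ and the $T_l$ with $\mu_l>(n+\beta)/2$, and let $G'\subset G$ be its preimage. Then
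$$\cE(G'),\ \ |\theta(Q)|,\ \ np,\ \ nc^-,\ \ n\deg T_0,\ \ |\ch_2T_0|,\ \ \sum(nr_l|\mu_l-n|+\Delta_l)$$
are at most $C_\delta(\sigma+1)$. Here $p$, $c^-$ and the sum refer to $G'$ and $T'$.
\end{lem}

\begin{proof}
Both $\beta$ and $n-\beta$ are at least $\delta n/2$. Since $u\ge n\rk I$, small $\kappa$ forces $I=0$. The factors of $T/T'$ have $\mu_l-\beta\le n-\mu_l$, so $\ch_2^\beta(T/T')\le n\sigma/\beta$. Thus replacing $G$ by $G'$ multiplies $\sigma$ by at most $1+n/\beta$, and we may assume $T=T'$.

Then \eqref{deficit} bounds $s$, $s'$, $nu$ and $\sum_{\mu_l\le n}(nr_l(n-\mu_l)+\Delta_l)$. It therefore bounds
$$\tfrac n2\deg T-\ch_2T\ =\ s'-\eta+\sum\nolimits_{\mu_l\le n}\big(\tfrac12r_l\mu_l(n-\mu_l)+\Delta_l\big).$$
So \eqref{eqB} bounds $np$, and \eqref{eqC} bounds $\cE(G')$ and $|\theta(Q)|$.

Shrink $\kappa$ so that $p$, $\deg T_0$ and all $|\mu_l-n|$ are at most $\delta n/4$. The definition of $s'$ then bounds $\sum_{\mu_l>n}\Delta_l-\ch_2T_0$ from above. Finally \eqref{eqB}, applied to the preimage of $T_0$, gives $\ch_2T_0\le\frac n2\deg T_0+\eta$.
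\end{proof}

We also need to control the torsion on $S$. The last inequality holds for every subsheaf of $T_0$. Push $T_0$ forward to a torsion-free sheaf on $\PP^3$ by a general projection. We claim its splitting type $\bigoplus\cO(a)$ on a general line satisfies
\begin{equation}\label{tors}
a\ \le\ n/2+\deg T_0+O(1).
\end{equation}
There are $\deg T_0$ summands. Those above the highest gap of size $>1$ come from a saturated subsheaf on $\PP^3$. The gap ensures that this subsheaf is preserved by multiplication by $H^0(\cO_X(1))$. So it is a subsheaf of $T_0$, and the mean of its $a$ is at most $n/2+O(1)$ by \eqref{RR}. This proves \eqref{tors}.

\subsection{Proof in case (I)}
Put $\zeta(j)=c(n-j-1)^2/2n$ for $j\le n-1$, and $\zeta(j)=0$ otherwise. Then
$$\sum\nolimits_{j\ge1}(j+1)\zeta(j)\ =\ cn^3/24+O(n^2).$$
Write $\sigma_i$ for the number $\sigma$ of a cut at $i$. We prove two estimates,
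\begin{align}
z(i)&\le\zeta(i)-\sigma_i/2+O(1)&&\text{for }i\in[\delta n,(1-\delta)n],\label{mid}\\
z(j)&\le\zeta(j)+C(\sigma_i+1)&&\text{for }i\in[n/3,2n/3]\text{ and all }j\ge1,\label{ends}
\end{align}
where $C$ does not depend on $\delta$ or $\eps$.

If $\sigma_i>\kappa n^2$ then \eqref{mid} holds for small $\eps$. This is because $z(i)\le h(b)=\zeta(b)-\sigma_i+O(1)$ and $\zeta(b)-\zeta(i)\le2C_0\eps n^2$.

So suppose $\sigma=\sigma_i\le\kappa n^2$, and use Lemma \ref{str}. Since $\deg T'=c+p-c^-$, the rank of $T'$ is bounded and $|c-n\rk T'|\le C_\delta(\sigma+1)/n$. By \eqref{RR},
\begin{equation}\label{poly}
\chi(T'_S(-j))-c(n-j-1)^2/2n
\end{equation}
is therefore a quadratic polynomial in $j/n$ with coefficients bounded by $C_\delta(\sigma+1)$. Moreover
\begin{equation}\label{h1}
h^1(T'_S(-j))\le C_\delta(\sigma+1)\qquad\text{for }0\le j\le n.
\end{equation}
For $T_l$ this is Proposition \ref{triv}, after twisting so that its slope lies in $[0,1)$. For $T_0$ it follows from \eqref{RR}, since \eqref{tors} bounds $h^0$ by $Cn\deg T_0$.

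Let $j_1=\lfloor(1-\delta/2)n\rfloor$. By Grauert-M\"ulich and Corollary \ref{van}, $H^1(T'_Z(-j))=0$ for $j\le j_1+1$. For $j\le j_1$ let $k\nu_j$ be the dimension of the cokernel of
$$H^0(T'_\Sigma(-j))\to H^0(T'_Z(-j)).$$
Then $\sum\nu_j\le\bar h^1(T'_\Sigma(-j_1-1))\le C_\delta(\sigma+1)$. These cokernels form a module over the polynomial ring on two general linear forms, generated by its piece $j=j_1$. So $\nu_j/(j_1-j+1)$ does not increase as $j$ decreases. (Pass to an initial module; for quotients of $\C[x,y]$ by monomial ideals this is clear.) It follows that $\nu_j\le C_\delta(\sigma+1)/n$ for $j\le i$.

Now $k(h(j)-h(j+1))$ is the rank of $H^0(T_\Sigma(-j))\to H^0(T_Z(-j))$. This is at least the corresponding rank for $T'\subset T$. Using \eqref{poly}, for $b\le j<i$ we get
\begin{align*}
h(j)-h(j+1)&\ \ge\ \chi(T'_S(-j))-\chi(T'_S(-j-1))-\nu_j\\
&\ \ge\ \zeta(j)-\zeta(j+1)-C_\delta(\sigma+1)/n.
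\end{align*}
Summing gives $h(i)\le\zeta(i)-\sigma+2\eps C_\delta(\sigma+1)+O(1)$. This proves \eqref{mid}.

For \eqref{ends} we may apply Lemma \ref{str} with $\delta=1/3$. If $\sigma_i>\kappa n^2$ the claim follows from $z(j)=O(n^2)$. Otherwise use
$$z(j)\ \le\ h^1(Q_S(-j))\ \le\ h^0(T'_S(-j))+h^1(G'_S(-j)).$$
Proposition \ref{triv} bounds the last term. The other term is nonincreasing in $j$, and for $j\le n-1$ it is bounded by \eqref{poly} and \eqref{h1}. This proves \eqref{ends}.

Let $\sigma_*$ be the least $\sigma_i$ with $i\in[n/3,2n/3]$. Substitute \eqref{mid} into \eqref{lower}, using \eqref{ends} and Lemma \ref{top} for the remaining terms. We get
$$0\ \le\ -\sigma_*n^2/13+C\delta\,\sigma_*n^2+O(n^2).$$
For small $\delta$ this forces $\sigma_*=O(1)$. Apply Lemma \ref{str} to this cut. It bounds $\theta(Q)$ and $\cE(G')$. The integers $p$, $c^-$ and $\deg T_0$ are $O(1/n)$, so they vanish. So do the $\mu_l-n$, which have bounded denominators. Thus $Q\subset G'$ is as required.\qed

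\subsection{Proof in case (II)}
One cut at $i=\lceil\delta n\rceil$ is enough. Since $c$ is bounded and $h(b)\ge0$, \eqref{deficit} gives $\sigma=O(n)$. A factor of $T/T'$ would contribute a multiple of $n^2$ to $\sigma$, by Proposition \ref{cut}(i), so $T=T'$. Lemma \ref{str} gives $I=0$ and $\deg T=O(1)$, so $T=T_0$.

Thus $T_\Sigma$ is supported on a curve, and $\phi(j):=h(j)-c(n/2-j-1)$ is convex. By \eqref{tors}, $h(j)$ is $O(1)$ for $j\ge\lfloor n/2\rfloor$ and vanishes for $j\ge n/2+O(1)$. By \eqref{eqA},
$$\phi(b)=-\tau+O(1),\qquad\text{where}\quad\tau:=s_1+s_2+\beta p/2+(n/2-\beta)c^-.$$
For $j\le b$ we have $\phi(j)\le\phi(b)+\beta p$. For $j<i$, Proposition \ref{triv} and \eqref{eqC} give $z(j)\le h(j)+C(\tau+1)$, while for $j\ge i$ we have $z(j)\le h(j)$. Bounding $\phi$ by its chord on $[b,n/2]$, we find that \eqref{lower} becomes
$$0\ \le\ -\tau n^2/50+C\delta^2\tau n^2+O(n^2).$$
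So $\tau=O(1)$ and $p=c^-=0$. The remaining claims follow from \eqref{eqC} and \eqref{eqB}. This completes the proof of Theorem \ref{sharp}.\qed

\section{Syzygy sheaves}
Write $P_F$ for the Hilbert polynomial of $F$. For pure $F$ let $\hat\mu_{\max}(F)$ be its maximal Simpson slope. Pure sheaves with fixed $P_F$ and bounded $\hat\mu_{\max}$ form a bounded family \cite[Theorem 3.3.7]{HL}.

\begin{lem}\label{hilb}
Fix a rational polynomial $P'$ of degree $d$ and a number $\mu_0$. For $t\gg0$, every pure $F$ of dimension $d$ with $\hat\mu_{\max}(F)\le\mu_0$ and $P_F<P'$ has $h^0(F(t))<P'(t)$.
\end{lem}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Put $f(t)=h^0(F(t))-P'(t)$. By the Le Potier-Simpson estimates \cite[Section 3.3]{HL}, each $f(t)$ is bounded above independently of $F$, and $F_Y$ is pure with bounded $\hat\mu_{\max}$.

If $P_{F_Y}(t)<P'(t)-P'(t-1)$ as polynomials, then by induction $f$ strictly decreases beyond some uniform $t_1$. Otherwise equality holds, so the $F_Y$ are bounded, and $t_1$-regular for some uniform $t_1$. Beyond $t_1$ we then have $H^{\ge2}(F(t))=0$, and $h^1(F(t))$ strictly decreases until it vanishes \cite[Lecture 14]{Mu}. Here $f(t)$ is $h^1(F(t))$ minus the positive constant $P'-P_F$. Since $f$ takes values in a fixed lattice, in both cases it becomes and stays negative after boundedly many steps.
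\end{proof}

Fix the polynomial $P$ of a Gieseker semistable sheaf $F_0$ of dimension $d$. Take $t\gg0$ and put $N=P(t)$. Then $K_t(F_0)$ has positive rank and Hilbert polynomial
$$P^\sharp(x)\ =\ N\chi(\cO(x))-P(t+x).$$
Note that a Hilbert polynomial determines $\rk$, $\deg$ and $\ch_2$.

If $d=4$ set $n=\mu(F_0(t))$. If $d=3$ set $n=2\ch_2(F_0(t))/\deg F_0$. By Riemann-Roch, semistable sheaves with the rank and degree of $P^\sharp$ lie in $\cQ$, in case (I) or (II) respectively, with $C_0$ independent of $t$. Also $\theta(K_t(F_0))\le0$.

\begin{prop}\label{rigid}
Suppose $d\ge3$. Let $K$ be reflexive and semistable, with the rank and degree of $P^\sharp$ and at least its $\ch_2$. Then there is an exact sequence
$$0\to K\to\cO^N\to F(t)\to0$$
with $F$ pure, $\hat\mu_{\max}(F)$ bounded independently of $t$, and $P_F\ge P$. If $d=4$ then $F$ is semistable, with the rank and degree of $P$.
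\end{prop}

\begin{proof}
Theorem \ref{sharp} gives $0\to K\to G\to F(t)\to0$ with $\rank G=N$, and gives all the stated properties of $F$ except $P_F\ge P$. Since $H^0(K)=0$, Corollary \ref{flat} gives
$$h^0(F(t))\ \ge\ h^0(G)\ \ge\ N-O(1).$$
Now $F$ and $F_0$ have the same rank and degree, while $\ch_2F\le\ch_2F_0-\cE(G)$. If $\cE(G)>0$ then $P_F(x)<P(x)-x^2/8$, which contradicts Lemma \ref{hilb}. So $G=\cO^N$ by Corollary \ref{flat}. Then $h^0(F(t))\ge P(t)$, and Lemma \ref{hilb} gives $P_F\ge P$.
\end{proof}

\begin{prop}\label{bij}
The functor $K_t$ gives a bijection between Gieseker (semi)stable sheaves with polynomial $P$ and those with polynomial $P^\sharp$.

If $d\ge3$ the latter are slope (semi)stable. In that case any semistable sheaf with the rank and degree of $P^\sharp$ has Hilbert polynomial $\le P^\sharp$, with equality only for these sheaves.
\end{prop}

\begin{proof}
Write $r(F)$ for multiplicity. We begin with two remarks.

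First let $F$ be Gieseker semistable with polynomial $P$, and let $0\ne F'\subset F$. By Lemma \ref{hilb} and boundedness,
\begin{equation}\label{git}
h^0(F'(t))/r(F')\ \le\ N/r(F),
\end{equation}
with equality exactly when $F'$ and $F$ have the same reduced Hilbert polynomial.

Second, let $F$ be pure with polynomial $P$ and bounded $\hat\mu_{\max}$, and semistable if $d=4$. If $F$ is not Gieseker (semi)stable, a subsheaf $F'$ witnessing this can be chosen in a bounded family. Then $K_t(F')\subset K_t(F)$ violates Gieseker (semi)stability, and also slope (semi)stability if $d\ge3$.
\smallskip

\noindent\textbf{The case $d\ge3$.} Let $F$ be Gieseker semistable and put $K=K_t(F)\subset\cO^N$. Let $K'\subset K$ be a saturated stable subsheaf of maximal slope. This slope is negative, because $K$ is reflexive and $H^0(K)=0$. So $K'\in\cQ$.

Take the smallest subspace $V'\subset\C^N$ with $K'\subset V'\otimes\cO$, and let $B=(V'\otimes\cO)/K'$. The kernel of $B\to F(t)$ lies in $K/K'$, so it is torsion-free with negative slopes. Thus the torsion in $B$ embeds in $F(t)$ and satisfies $\ch_2\le\frac n2\deg$.

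Let $B_l$ be the HN factors of $B$ modulo torsion. They have positive slopes: $B$ is globally generated, and a torsion-free quotient of degree 0 would be trivial, contradicting the choice of $V'$. Their slopes are at most $n$ if $d=4$, and are bounded if $d=3$. Theorem \ref{sharp} and Bogomolov give
$$-C\ \le\ \theta(K')\ =\ \ch_2B-\tfrac n2\deg B\ \le\ -\tfrac12\sum\deg B_l\,(n-\mu(B_l)).$$
If $d=3$ there can be no $B_l$. If $d=4$ we get $n-\mu(B_l)=O(1)$. So $B_l$ has bounded rank and degree at least $n/2$, whence $n-\mu(B_l)=O(1/n)$ and $\mu(B_l)=n$.

In either case $B\to F(t)$ must be injective, with image $F'(t)$ say. The inequality $\mu(K')\ge\mu(K)$ now reads $\dim V'/r(F')\ge N/r(F)$. By \eqref{git} it is an equality, and $K'=K$ if $F$ is Gieseker stable.

Conversely let $K$ be semistable with the rank and degree of $P^\sharp$, and suppose $P_K\ge P^\sharp$. Apply Proposition \ref{rigid} to $K^{**}$. It gives $P_{K^{**}}\le P^\sharp$, so $K=K^{**}$ and $P_F=P$. Thus $F$ lies in a bounded family, $\C^N=H^0(F(t))$ and $K=K_t(F)$. The second remark finishes this case.
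\smallskip

\noindent\textbf{The case $d\le2$.} Let $K$ be the kernel of a surjection $\cO^N\to F(t)$ with $P_F=P$. Its saturated subsheaves of degree 0 are the $K\cap(V'\otimes\cO)$. So $K$ is Gieseker semistable if and only if
\begin{equation}\label{git2}
P_{F'}/\dim V'\ \ge\ P/N
\end{equation}
whenever $0\ne V'\subsetneq\C^N$ generates $F'(t)$. Stability corresponds to strict inequality. By \eqref{git}, $K_t$ preserves Gieseker (semi)stability.

Conversely let $K$ be Gieseker semistable with polynomial $P^\sharp$. Put $G=K^{**}$ and $e=-\ch_2K=\ch_2F_0$. If $d\le1$ then $\cE(G)=0$. If $d=2$ then $N\to\infty$ with $t$, while $N':=h^0(G)\ge N-O(1)$ by Corollary \ref{flat}. Semistability, applied to $K\cap\cO^{N'}$, gives
$$eN'/N\ \le\ -\ch_2(K\cap\cO^{N'})\ \le\ \ch_2(G/K)\ =\ e-\cE(G).$$
So again $\cE(G)=0$. Hence $G=\cO^N$, and $G/K=F(t)$ with $P_F=P$.

Let $\bar F$ be the quotient of $F$ by its largest subsheaf of dimension $<d$. By \eqref{git2} every quotient $F''$ of $F$ has $h^0(F''(t))\ge Nr(F'')/r(F)$. The Le Potier-Simpson estimate then bounds the minimal Simpson slope of $\bar F$ from below, and so bounds $\hat\mu_{\max}(\bar F)$. Since $h^0(\bar F(t))\ge N$, Lemma \ref{hilb} gives $P_{\bar F}\ge P$. So $F=\bar F$, and we conclude as before.
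\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $P_0=P$ and $P_{a+1}=P_a^\sharp$, choosing each $t$ large in turn. Let $\Psi$ be the composition of the first four functors. Since $\cO_X$ is spherical, $\Psi$ is an autoequivalence \cite{ST}. The first step gives a torsion-free sheaf, which has homological dimension at most 3. So three more steps give a vector bundle, and (i) follows from Proposition \ref{bij}.

Let $K$ be as in (ii). By Proposition \ref{rigid} it is the kernel of a surjection $\cO^N\to F(t)$, where $F$ is semistable with the rank and degree of $P_3$, and $P_F\ge P_3$. But $P_3=P_2^\sharp$, so Proposition \ref{bij} gives $P_F\le P_3$. Hence $P_K=P_4$. Four applications of Proposition \ref{bij} now show that $K$ is one of the bundles in (i).
\end{proof}

\section{Compactness}
Fix $M$ and $w=\Psi(v)$ as in the Introduction. Only finitely many topological bundles have Chern character $w$, so we may treat them one at a time.

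The space $\Omega^{0,2}(\End_0)$ carries the quadratic form $q(\alpha)=\int\tr(\alpha\wedge\alpha)\wedge\Omega$. After scaling $q$ by a constant, there is a real splitting $\alpha=\alpha^++\alpha^-$ such that
$$\Re q(\alpha)=\|\alpha^+\|^2-\|\alpha^-\|^2,$$
and the $\Phi_0$-instanton equation is $\Lambda F_A=0=(F_A^{0,2})^+$ \cite{DT,CL}. Here $\|\cdot\|$ is the $L^2$ norm. Since $w$ is a Hodge class, Chern-Weil theory gives, for every connection,
\begin{equation}\label{CW}
q(F_A^{0,2})=0\qquad\text{and}\qquad\|F_A\|^2=e(w)+4\|\pi_7F_A\|^2.
\end{equation}
Here $\pi_7$ is defined by $\Phi_0$, and $e(w)$ is a fixed positive multiple of $c_1^2\cdot H^2/\rank-2\ch_2$.

\begin{proof}[Proof of Theorem \ref{B}]
By \eqref{CW}, $\Phi_0$-instantons have $F^{0,2}_A=0$. So they correspond to polystable bundles of class $w$ \cite{UY}. By Theorem \ref{A} these are precisely the stable bundles $\Psi(F)$ with $F\in M$. The correspondence is a homeomorphism \cite{LT}.

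Now let $\Phi_a\to\Phi_0$ in $C^\infty$, and let $A_a$ be a $\Phi_a$-instanton with curvature $F_a$. Then $\|\pi_7F_a\|=o(1)\|F_a\|$. So \eqref{CW} gives
$$\|F_a\|^2\to e(w),\qquad\|\Lambda F_a\|\to0,\qquad\|F_a^{0,2}\|\to0.$$
The monotonicity formula and $\epsilon$-regularity theorem of \cite[Section 2]{CW} hold for these connections, with constants uniform in $a$. So a subsequence converges smoothly, modulo gauge, away from the closed set of points $x$ where
\begin{equation}\label{bubble}
\lim_{r\to0}\,\liminf_a\,r^{-4}\int_{B_r(x)}|F_a|^2\ \ge\ \epsilon_0^2.
\end{equation}
This set has finite 4-dimensional Hausdorff measure.

The limit $A_\infty$ is Hermitian Yang-Mills, with $\|F_\infty\|^2\le e(w)$ and the given determinant. By \cite[Theorems 2 and 3]{BS} it defines a polystable reflexive sheaf $K$ on $X$, and it extends smoothly wherever $K$ is locally free. Its Chern-Weil form represents the second Chern character of $K$ \cite[Section 3]{SW}. Therefore $\ch_2K\ge\ch_2(w)$.

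By Theorem \ref{A}(ii), $K$ is locally free and $\ch_2K=\ch_2(w)$. So $F_\infty$ is bounded and no energy is lost: the measures $|F_a|^2$ converge to $|F_\infty|^2$. Hence no point satisfies \eqref{bubble}, and the subsequence converges smoothly on $X$ to a point of $M$.

It follows that $\cI_\Phi(w)$ lies in any given neighbourhood of $M$ once $\Phi$ is close to $\Phi_0$. We may choose that neighbourhood to consist of irreducible connections with uniformly bounded curvature. Then $\cI_\Phi(w)$ is compact by Uhlenbeck's theorem and elliptic regularity.
\end{proof}

\section{The virtual cycle}
By Theorem \ref{B}, a short path from $\Phi$ to $\Phi_0$ gives a homotopy of Fredholm sections with compact zero set. So we may take $\Phi=\Phi_0$. The equivalence $\Psi$ identifies the derived moduli spaces and, up to a constant, their shifted symplectic forms \cite{BD}. Rescaling the form does not affect the virtual cycle. So we may regard $M$ as the moduli space of stable bundles of class $w$. We compare two global charts for it.

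\subsection*{The gauge theoretic chart}
Let $\cB$ be the space of irreducible connections of high Sobolev class satisfying $\Lambda F_A=0$, modulo gauge. This equation is transverse, so $\cB$ is a Hilbert manifold. Let $\cL=\cL^+\oplus\cL^-$ be the bundle with fibre $\Omega^{0,2}(\End_0)$, and let $f=F^{0,2}_A$. Then $[\cI_{\Phi_0}(w)]^{\vir}$ is the Euler class of $f^+$. Along $M$ we have $T_\cB\cong\Omega^{0,1}/\dbar\Omega^0$ and $df=\dbar$. Write $H^p$ for $H^p(\End_0)$ at a point of $M$.

\subsection*{The Oh-Thomas chart}
In \cite[Sections 5, 7, 8]{OT2} Oh-Thomas construct a manifold $V\supset M$, a complex bundle $E$ with a quadratic form $q$, and a section $s$. There is a splitting $E=E^+\oplus E^-$, with $E^-=iE^+$ and $q$ real and positive definite on $E^+|_M$. These have the following properties.
\begin{itemize}
\item $V$ is covered by holomorphic charts $(V_i,E_i,s_i)$ with $s=s_i+O(s_i^2)$, where $s_i$ generates the ideal $J$ of $M_i=M\cap V_i$.
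\item On $M$ the complex $T_V\xrightarrow{ds}E\xrightarrow{\,a\,}T_V^*$, with $a=(ds)^*$, is the virtual tangent complex with its Serre duality. The section $s_i$ gives the map of complexes defining the obstruction theory.
\item $[M]^{\vir}_{BJ}$ is the Euler class of $s^+$, whose zero set is $M$.
\end{itemize}
Here $O(s^m)$ denotes a smooth combination of $m$-fold products of real components of $s$. The second property gives $a(s)=O(s^2)$. So we may extend $a$ over $V$, as a real linear map, with $a(s)=0$. We shrink $V$ and $\cB$ around $M$ freely.

\begin{lem}\label{map}
There is an embedding $\psi\colon V\to\cB$ extending the inclusion of $M$, and a smooth real linear map $\varphi\colon E\to\psi^*\cL$ with $\varphi(s)=\psi^*f$, with the following property. Along $M$, $d\psi$ identifies $\ker ds$ with $H^1$, and $\varphi$ sends each $e\in\ker a$ to a $\dbar$-closed form representing $[e]\in H^2$.
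\end{lem}

\begin{proof}
For small $V_i$, the space $M_i$ is isomorphic to the analytic Kuranishi space of a bundle \cite{Mi}. So its universal bundle is given by $\dbar+\alpha_i$, where $\alpha_i$ extends to a holomorphic map $V_i\to\Omega^{0,1}(\End_0)$. The Dolbeault complex of this family computes the virtual tangent complex. Represent the identification by a holomorphic chain map, with middle component $\varphi_i$.

The curvature $F^{0,2}(\alpha_i)$, taken modulo $J^2$, represents the obstruction to extending the universal bundle over the thickening defined by $J^2$. So does $\varphi_i(s_i)$ \cite{Il,HT}, up to a universal sign which we absorb into $\varphi_i$. Locally they therefore differ by $\dbar\gamma$, where $\gamma$ has coefficients in $J$. Subtracting $\gamma$ from $\alpha_i$ gives
$$F^{0,2}(\alpha_i)=\varphi_i(s)+O(s^2).$$
By stability and the implicit function theorem, a smooth family of complex gauge transformations moves $\dbar+\alpha_i$ into $\cB$. The resulting map $\psi_i\colon V_i\to\cB$ is locally unique. On overlaps $\alpha_i$ and $\alpha_j$ are gauge equivalent over the scheme $M_i\cap M_j$, so $\psi_i=\psi_j+O(s)$.

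Taking centres of mass with respect to a partition of unity gives a global $\psi$ with $\psi=\psi_i+O(s)$. Changing $\psi_i$ by $\xi(s)$, for a linear map $\xi\colon E\to T_\cB$, changes $\varphi_i|_M$ by $\dbar\circ\xi$ and $d\psi_i|_M$ by $\xi\circ ds$. This preserves the required property. Absorbing the $O(s^2)$ terms, we get local solutions $\varphi$ of $\varphi(s)=\psi^*f$. We average them with the partition of unity.

Finally $d\psi$ is injective on $\ker ds$, and $T_\cB$ has infinite rank. So a further change by a generic $\xi(s)$ makes $\psi$ an immersion along $M$, and hence an embedding near $M$.
\end{proof}

\begin{lem}\label{neg}
We may also assume that $\Re q(\varphi e)<0$ for all nonzero $e\in E^-$.
\end{lem}

\begin{proof}
Along $M$ this already holds on $E^-\cap\ker a$, where both quadratic forms compute the Serre pairing. Choose a real linear injection $\gamma\colon T_V^*\to\psi^*\cL^-$. By compactness, after scaling $\gamma$ up we have $\Re q(\varphi e)<\|\gamma(ae)\|^2$ for all nonzero $e\in E^-|_M$.

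Take uniformly bounded real functions $\rho_m$ on $X$ with $\rho_m\to0$ and $\rho_m^2\to1$ weakly. Then
$$\Re q\big(\varphi e+\rho_m\gamma(ae)\big)\ \longrightarrow\ \Re q(\varphi e)-\|\gamma(ae)\|^2$$
uniformly on the unit sphere bundle. So replace $\varphi$ by $\varphi+\rho_m\gamma\circ a$ for large $m$. This changes neither $\varphi(s)$ nor $\varphi|_{\ker a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{neg}, $\varphi(E^-)$ lies in the graph of a finite rank map $\Theta\colon\cL^-\to\cL^+$ of $L^2$ norm less than 1. Extend $\Theta$ from $\psi(V)$ to $\cB$. Since $\|f^+\|=\|f^-\|$ by \eqref{CW}, the Fredholm sections $f^+-t\Theta f^-$ for $t\in[0,1]$ all have zero set $M$. So we may compute the Euler class using $g:=f^+-\Theta f^-$.

The map $\chi:=\varphi^+-\Theta\varphi^-$ kills $E^-$, so
$$\psi^*g\ =\ \chi(s^+).$$
We claim that along $M$ the pair $(d\psi,\chi)$ is a quasi-isomorphism from $ds^+\colon T_V\to E^+$ to $dg\colon T_\cB\to\cL^+$.

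The images of $ds$ and $\dbar$ are isotropic, whereas $\Re q$ is negative definite on $E^-$ and on the graph of $\Theta$. So both kernels are $H^1$. Both operators have index $\vd=2h^1-h^2$, so it remains to prove injectivity on cokernels.

The orthogonal complement of the image of $ds^+$ is $E^+\cap\ker a$. Suppose a nonzero $e$ in this space has $\chi(e)=dg(\alpha)$. Then $\varphi e-\dbar\alpha$ lies in the graph of $\Theta$. But it is a closed form representing $[e]$, so $q(\varphi e-\dbar\alpha)=q(e)>0$. This contradiction proves the claim.

The claim identifies the orientation lines. Since $d\psi$ is injective, it also shows that $\chi$ is injective on $E^+$. Extend $\chi(E^+)$ to a finite rank subbundle of $\cL^+$ over $\cB$. By the claim $g$ is transverse to this subbundle, and its preimage is a manifold of dimension $\vd+\rank E^+=\dim V$. This manifold contains $\psi(V)$, so the two agree near $M$. Thus $(V,E^+,s^+)$ is a finite dimensional reduction of $g$, and their Euler classes are equal.
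\end{proof}

\appendix
\section{Almost flat bundles on surfaces}\label{app}
We prove Lemma \ref{gap}. All constants are uniform because $S$ moves in a compact family.

Put $r=\rank E$ and $\cE=\cE(E)$. We may assume $|\mu(E)|\le1$, since otherwise $r\le2\cE$. Dualising if necessary, we may also assume $H^0(E)=0$. Give $E^*$ its Hermitian Yang-Mills connection. By Chern-Weil its full curvature satisfies $\int|F|^2\le C\cE$. Throughout, $|\cdot|$ is the Hilbert-Schmidt norm.

\subsection*{An approximate trivialisation}
Fix a finite good cover of $S$ by small convex balls $B_\alpha$. In radial gauge about $y\in B_\alpha$, the connection form at $x$ is bounded by the integral of $C|F|$ along the geodesic from $y$ to $x$. Averaging over $y$, we find unitary frames $u_\alpha\colon\C^r\to E^*|_{B_\alpha}$ with $\int|\nabla u_\alpha|^2\le C\cE$.

By the Poincar\'e inequality, the transition functions are within $L^2$ distance $C\sqrt\cE$ of constant unitary matrices $g_{\alpha\beta}$. On triple overlaps these satisfy $|g_{\alpha\beta}g_{\beta\gamma}-g_{\alpha\gamma}|\le C\sqrt\cE$. Change the frames by constants so that $g_{\alpha\beta}=1$ on a spanning tree of the nerve. The nerve is simply connected, so each remaining edge is a product of boundedly many conjugates of triangles. Hence $|g_{\alpha\beta}-1|\le C\sqrt\cE$ for all edges.

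Patching the $u_\alpha$ by a partition of unity now gives $u\colon\C^r\to E^*$ of operator norm at most 1, with
$$\int|\nabla u|^2+|1-uu^*|^2\ \le\ C\cE.$$

\subsection*{Counting sections}
Let $W=H^0(E^*\otimes K_S)$. The Bochner formula for $s\in W$ involves only the mean curvature, which is bounded. So the mean value inequality gives $\sup|s|\le C\|s\|$, with $C$ independent of $r$. That is, the evaluation maps on $W$ have bounded operator norm. The hermitian form
$$\|\dbar(u^*s)\|^2+\|s-uu^*s\|^2$$
on $W$ therefore has trace at most $C\cE$. So it is at most $\epsilon\|s\|^2$ on a subspace of codimension at most $C\cE/\epsilon$.

On this subspace $\|u^*s\|\ge(1-\sqrt\epsilon)\|s\|$. Take $\epsilon$ small compared with the first nonzero eigenvalue of $\dbar^*\dbar$ on $K_S$. Then projecting $u^*s$ to $H^0(K_S)^r$ is injective on the subspace. Thus
$$h^2(E)\ =\ \dim W\ \le\ r\,p_g(S)+C\cE.$$
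On the other hand $H^0(E)=0$, so Riemann-Roch gives
$$h^2(E)\ \ge\ r(1+p_g(S))+\ch_2E-\deg E\ \ge\ r(1+p_g(S))-\cE-C\sqrt{r\cE}.$$
Comparing the two bounds gives $r\le C\cE$.\qed

\begin{thebibliography}{BMT}
\bibitem[BS]{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994.
\bibitem[BMT]{BMT} A. Bayer, E. Macr\`i and Y. Toda, \emph{Bridgeland stability conditions on threefolds I}, J. Algebraic Geom. 23 (2014).
\bibitem[BJ]{BJ} D. Borisov and D. Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi-Yau four-folds}, arXiv:1504.00690.
\bibitem[BD]{BD} C. Brav and T. Dyckerhoff, \emph{Relative Calabi-Yau structures II}, Selecta Math. 27 (2021).
\bibitem[CL]{CL} Y. Cao and N. C. Leung, \emph{Donaldson-Thomas theory for Calabi-Yau 4-folds}, arXiv:1407.7659.
\bibitem[CW]{CW} X. Chen and R. Wentworth, \emph{Compactness for $\Omega$-Yang-Mills connections}, arXiv:2106.09131.
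\bibitem[DT]{DT} S. K. Donaldson and R. P. Thomas, \emph{Gauge theory in higher dimensions}, in The geometric universe, Oxford, 1998.
\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld and Y. Mustopa, \emph{Stability of syzygy bundles on an algebraic surface}, arXiv:1211.6921.
\bibitem[Fe]{Fe} S. Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. 765 (2020).
\bibitem[FT]{FT} S. Feyzbakhsh and R. P. Thomas, \emph{Curve counting and S-duality}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).
\bibitem[FR]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).
\bibitem[FLZ]{FLZ} L. Fu, C. Li and X. Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd edition, Cambridge, 2010.
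\bibitem[HT]{HT} D. Huybrechts and R. P. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes}, Math. Ann. 346 (2010).
\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.
\bibitem[IQS]{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, arXiv:1508.00690.
\bibitem[JS]{JS} D. Joyce and Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem[JU]{JU} D. Joyce and M. Upmeier, \emph{Bordism categories and orientations of moduli spaces}, preprint, 2025.
\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Le]{Le} C. Lewis, \emph{Spin(7) instantons}, D.Phil. thesis, Oxford, 1998.
\bibitem[LT]{LT} M. L\"ubke and A. Teleman, \emph{The Kobayashi-Hitchin correspondence}, World Scientific, 1995.
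\bibitem[Mi]{Mi} K. Miyajima, \emph{Kuranishi family of vector bundles and algebraic description of the moduli space of Einstein-Hermitian connections}, Publ. RIMS 25 (1989).
\bibitem[Mu]{Mu} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton, 1966.
\bibitem[OT1]{OT1} J. Oh and R. P. Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. 172 (2023).
\bibitem[OT2]{OT2} J. Oh and R. P. Thomas, \emph{Complex Kuranishi structures and counting sheaves on Calabi-Yau 4-folds, II}, arXiv preprint, 2023.
\bibitem[Re]{Re} N. Rekuski, \emph{Stability of kernel sheaves associated to rank one torsion-free sheaves}, arXiv:2303.13459.
\bibitem[ST]{ST} P. Seidel and R. P. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).
\bibitem[SW]{SW} B. Sibley and R. Wentworth, \emph{Analytic cycles, Bott-Chern forms, and singular sets for the Yang-Mills flow on K\"ahler manifolds}, arXiv:1402.3808.
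\bibitem[Sy]{Sy} \emph{Stability of syzygy bundles of Gieseker stable sheaves on surfaces}, arXiv:2612.40463.
\bibitem[Ti]{Ti} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).
\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}
\end{document}
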